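# From Certification to Estimation: A Computational Framework for $M$-Estimators with General Norm Regularizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Error bounds for regularized $M$-estimators are governed by the dual norm of the noise. For many structured models this norm cannot be computed efficiently, and a tractable relaxation has to be designed by hand. Any such relaxation gives an algorithm that certifies an upper bound on the dual norm of a Gaussian vector. This paper proves a converse for every norm. We state one main theorem, which converts an arbitrary certification algorithm, used as a black box, into a subgradient-type oracle for a convex relaxation. In dimension $p$ the conversion loses a factor $O(\sqrt{\log p})$ in polynomial time, and a universal constant in quasi-polynomial time. It follows that the Gaussian is, up to these factors, the hardest sub-Gaussian distribution for certifying any norm, which is a computational form of Talagrand's comparison theorem. It also follows that every certifier yields estimators with deterministic error bounds under restricted strong convexity. For Gaussian noise we prove a sharp statement: in every additive spiked model, the threshold for efficient recovery is at most the threshold for efficient certification.

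## 1. Introduction

A standard way to estimate a structured parameter $\theta^*\in\mathbb R^p$ is to minimize a convex loss $\mathcal L$ plus a multiple $\lambda_n$ of a norm $\mathcal R$. Negahban, Ravikumar, Wainwright and Yu [1] gave a common analysis of such estimators. The noise enters it through one condition, $\lambda_n\ge 2\mathcal R^*(\nabla\mathcal L(\theta^*))$, where $\mathcal R^*$ is the dual norm. This condition is convex, so by Talagrand's comparison theorem [2] a bound for Gaussian noise carries over to all sub-Gaussian noise.

The norms in the examples of [1] are easy to compute. The natural norms for low-rank tensors, biclusters, and matrices that are both sparse and low-rank are not. One then substitutes a smaller, tractable norm and accepts a slower rate. Such a substitute always solves a simpler task: given a Gaussian vector $g$, it *certifies* an upper bound on $\mathcal R^*(g)$.

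A general certifier, however, need not involve convexity. It may refuse every input that does not look Gaussian, and it outputs a single bit. Is certification nevertheless enough to recover the statistical theory?

### Past Work

The analysis of [1] has been extended to general norms (e.g., [3, 4]). The statistical price of particular relaxations has been studied in [5, 6, 7]. Barak and Moitra [6] use the implication from tractable norms to certification as evidence of computational limits. When the certifier is itself a convex program, Talagrand's theorem applies to it directly; Diakonikolas et al. [8] use this for sum-of-squares certificates of moments.

The comparison theorem has recently received new proofs and extensions [9, 10], and Talagrand's convexity conjecture has been proved [11]. Chaining structures can also be computed in time polynomial in the size of the index set [12], which here is typically exponential. To our knowledge, none of these results gives an efficient procedure from oracle access to a nonconvex set.

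In average-case complexity, certification (or refutation) and recovery are treated as separate tasks, with separate lower bounds [13, 14, 15]. For graph coloring, Kothari et al. [15] note that they know no reduction in either direction. The closest general results are those of Kothari and Livni [16] and Vadhan [17], who derive learning algorithms from algorithms that refute random labels. They concern prediction from independent labeled examples, and give neither a convex relaxation nor a transfer to dependent noise.

### Our Contributions

We answer the question above affirmatively. Theorem 1 turns any certifier for Gaussian inputs into an oracle that can take the place of a subgradient of the regularizer. From it we obtain:

- one algorithm that certifies the norm under every sub-Gaussian distribution, without knowing the distribution (Corollary 1);
- estimators for general convex losses, with deterministic bounds in the style of [1] (Corollaries 2–4).

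The oracle is described by two norms, and Proposition 1 shows that no black-box construction can use just one. Theorem 2 reduces recovery to certification under Gaussian noise, with a sharp constant.

The proofs steer a Gaussian random walk so that its probability of being accepted is preserved. Either the walk advances in a prescribed direction, or the gradients that block it give a short description of that direction. Steering by estimated acceptance probabilities appears in computational concentration of measure [18, 19] and in the Föllmer drift [20]. Moving orthogonally to constraints is familiar from discrepancy theory [21], and the reading of chaining as coding from [22].

Section 2 gives the definitions and Section 3 the main theorem. Section 4 derives convergence rates, and Section 5 treats Gaussian noise. The longer proofs are in the appendices.

## 2. Problem Formulation and Some Key Properties

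### 2.1 Losses, norms and noise

Throughout, $p\ge2$, $\|\cdot\|$ is the Euclidean norm, and $g\sim N(0,I_p)$. The regularizer $\mathcal R$ is an arbitrary norm on $\mathbb R^p$, with dual $\mathcal R^*(w)=\sup_{\mathcal R(\theta)\le1}\langle w,\theta\rangle$. The loss $\mathcal L$ is convex and differentiable, and
$$\delta\mathcal L(\Delta):=\mathcal L(\theta^*+\Delta)-\mathcal L(\theta^*)-\langle\nabla\mathcal L(\theta^*),\Delta\rangle .$$
A random vector $w$ is *$\sigma$-sub-Gaussian* if $\mathbb P[|\langle u,w\rangle|\ge t]\le2\exp(-t^2/2\sigma^2)$ for all unit vectors $u$ and all $t>0$. Its coordinates may be dependent.

Algorithms use exact real arithmetic, can draw Gaussian variables, and are Borel measurable.

### 2.2 Certifiers

**Definition 1.** A *$\tau$-certifier* for $\mathcal R$ is a possibly randomized algorithm that never accepts an input $w$ with $\mathcal R^*(w)>\tau$, and accepts $g$ with probability at least $1/2$.

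**Example 1 (Tractable relaxations).** Suppose that a norm $\mathcal R_0\le\mathcal R$ has a computable dual. Thresholding $\mathcal R_0^*$ at the median $\tau$ of $\mathcal R_0^*(g)$ gives a $\tau$-certifier.

**Example 2 (Tensors).** For the nuclear norm on $d\times d\times d$ tensors, $\mathcal R^*(g)$ has order $\sqrt d$. The known polynomial-time certifiers have $\tau=d^{3/4}$ up to logarithmic factors [6, 7].

If a $\tau$-certifier exists and $\mathcal R(\theta)\le 1$, then $\mathbb P[|\langle\theta,g\rangle|\le\tau]\ge1/2$. The median of $|N(0,1)|$ exceeds $2/3$, so $\|\theta\|\le 3\tau/2$. Hence
$$\mathcal R^*(u)\le\tfrac32\tau\|u\|\qquad\text{for all }u. \tag{1}$$

### 2.3 Relaxation oracles

A subgradient of $\mathcal R$ at $r$ is a vector $a$ with $\mathcal R^*(a)\le1$ and $\langle a,r\rangle=\mathcal R(r)$. We weaken the second requirement.

**Definition 2.** Let $\underline{\mathcal R}\le\mathcal R$ be a norm. A *relaxation oracle* for $(\underline{\mathcal R},\mathcal R)$ takes $r\in\mathbb R^p$ and $\delta\in(0,1)$. It returns a vector $a$ that always satisfies $\mathcal R^*(a)\le1$, and that satisfies $\langle a,r\rangle\ge\underline{\mathcal R}(r)$ with probability at least $1-\delta$.

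Neither norm is required to be computable.

### 2.4 A key consequence of a relaxation oracle

Fix a center $c$, a radius $D$ and a weight $\lambda_n>0$. Start from $\Delta_1=0$. At step $t$, let $a_t$ be the oracle's answer at $\Delta_t$, with failure probability $\delta/T$. Let $\Delta_{t+1}$ be the projection of
$$\Delta_t-\frac{D}{G\sqrt T}\big(\nabla\mathcal L(c+\Delta_t)+\lambda_na_t\big)$$
onto the ball of radius $D$. Here $G$ bounds the norm of the vector in parentheses. The estimator is $\widehat\theta=c+\frac1T\sum_{t\le T}\Delta_t$.

**Lemma 1.** *If $T\ge(DG/2\lambda_n\varepsilon)^2$, then with probability at least $1-\delta$,*
$$\mathcal L(\widehat\theta)+\lambda_n\underline{\mathcal R}(\widehat\theta-c)\le\mathcal L(\theta)+\lambda_n\mathcal R(\theta-c)+2\lambda_n\varepsilon\qquad\text{whenever }\|\theta-c\|\le D. \tag{2}$$

*Proof.* The regret bound for projected gradient descent, valid for any sequence of vectors [23], gives
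$$\frac1T\sum_{t\le T}\langle\nabla\mathcal L(c+\Delta_t)+\lambda_na_t,\ \Delta_t-\Delta\rangle\le\frac{DG}{\sqrt T}\qquad\text{for }\|\Delta\|\le D. \tag{3}$$
With probability at least $1-\delta$ we have $\langle a_t,\Delta_t\rangle\ge\underline{\mathcal R}(\Delta_t)$ for all $t$. Always $\langle a_t,\Delta\rangle\le\mathcal R(\Delta)$. Convexity of $\mathcal L$ and $\underline{\mathcal R}$ now gives (2). ∎

Thus $\widehat\theta$ satisfies the usual basic inequality. What remains is to find a tractable oracle for which $\underline{\mathcal R}^*$ is small on noise.

## 3. Relaxations for General Norms

**Theorem 1.** *Given a $\tau$-certifier for $\mathcal R$, there are a norm $\underline{\mathcal R}\le\mathcal R$ and a relaxation oracle for $(\underline{\mathcal R},\mathcal R)$, with $\|a\|\le100p/\tau$, such that*
$$\mathbb P\big[\underline{\mathcal R}^*(w)>\sigma\bar\tau\sqrt k\big]\le e^{-k} \tag{4}$$
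*for every $\sigma$-sub-Gaussian vector $w$ and every integer $k\ge1$. Either of the following can be achieved.*

(a) *$\bar\tau=720\,\tau\sqrt{\lceil\log_2p\rceil}$, and the oracle uses $p^{O(1)}\log(2/\delta)$ operations and calls to the certifier.*

(b) *$\bar\tau=c_0\tau$ for a universal constant $c_0$, and the oracle uses $p^{O(\log p)}\log(2/\delta)$ operations and calls to the certifier.*

**Remarks.**

(i) The oracle knows only $p$, $\tau$ and the answers of the certifier. The norm $\underline{\mathcal R}$ depends on the certifier, but not on the data or the noise distribution.

(ii) Apply part (b) to the inefficient certifier that thresholds $\mathcal R^*$ at its Gaussian median. Since $\mathcal R^*\le\underline{\mathcal R}^*$, we obtain $\mathbb E\mathcal R^*(w)\le C\sigma\,\mathbb E\mathcal R^*(g)$. This is Talagrand's comparison theorem for norms, which our proof does not use.

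Our first corollary is the computational version of that inequality.

**Corollary 1 (Universality of certification).** *Given a $\tau$-certifier and parameters $\sigma,k,\delta$, there is an algorithm with the following properties. It never accepts $w$ with $\mathcal R^*(w)>2\sigma\bar\tau\sqrt k$. It accepts every $\sigma$-sub-Gaussian random vector with probability at least $1-e^{-k}-\delta$. Its level $\bar\tau$ and running time are as in either part of Theorem 1.*

*Proof.* Rescale so that $\sigma\sqrt k=1$. Reject if $\|w\|>100p\bar\tau/\tau$. Otherwise run the method of Section 2.4 with $\mathcal L(\theta)=-\langle w,\theta\rangle$, $c=0$, $D=1$, $\lambda_n=\bar\tau$, $G=200p\bar\tau/\tau$ and $T=\lceil 4G^2\rceil$. Put $\bar a=\frac1T\sum_ta_t$, and accept if $\|w-\bar\tau\bar a\|\le1/2$. By (1), acceptance implies $\mathcal R^*(w)\le\bar\tau+\tau\le2\bar\tau$.

Suppose now that $\underline{\mathcal R}^*(w)\le\bar\tau$, which by (4) has probability at least $1-e^{-k}$. The bound on $\|a\|$ implies $\underline{\mathcal R}\le(100p/\tau)\|\cdot\|$, so $w$ passes the first check. If all oracle calls succeed, then $\langle\bar\tau a_t-w,\Delta_t\rangle\ge0$ for every $t$. Then (3) gives $\langle w-\bar\tau\bar a,\Delta\rangle\le1/2$ on the unit ball, and $w$ is accepted. ∎

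Consequently, hardness of certification under any one sub-Gaussian law implies hardness under the Gaussian law, up to the stated factors. That law need not even be efficiently samplable. The proof also shows that a relaxation oracle yields a certifier, so the two notions are equivalent up to these factors.

One might hope for a single convex function that can be evaluated efficiently, at least approximately. The next result rules this out for black-box constructions. For constant $K$, any such construction with $\exp(o(\tau^2))$ queries gives only the trivial level $\sqrt p$.

**Proposition 1 (Two norms are needed).** *Let $\tau\ge2$ and $K\ge1$. Suppose that each Borel set $A\subseteq\mathbb R^p$ is assigned a convex function $F_A\ge0$, with $F_A\ge\mathcal R^*$ whenever membership in $A$ is a $\tau$-certifier for $\mathcal R$. Suppose that an algorithm with at most $\frac1{20}e^{\tau^2/128}$ membership queries returns, for all $A$ and $x$, a value in $[F_A(x),KF_A(x)]$ with probability at least $0.99$. Let $A_0$ be the ball of radius $2\sqrt p$. Then $F_{A_0}\ge K^{-2}\sqrt{p/2}$ on at least a quarter of the sphere of radius $\sqrt p$.*

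## 4. Convergence Rates for $M$-Estimators

### 4.1 General losses

We impose the noise condition and restricted strong convexity of [1], both stated for the norm $\underline{\mathcal R}$.

- **(G1)** $\lambda_n\ge2\underline{\mathcal R}^*(\nabla\mathcal L(\theta^*))$.
- **(G2)** $\delta\mathcal L(\Delta)\ge\kappa\|\Delta\|^2-\nu\,\underline{\mathcal R}^2(\Delta)$ for all $\|\Delta\|\le2D$, where $\kappa>0$ and $\nu\ge0$.

**Corollary 2.** *Assume* (G1), (G2) *and $\|\theta^*-c\|\le D$. Put $H=\mathcal R(\theta^*-c)+\varepsilon$. Whenever (2) holds,*
$$\|\widehat\theta-\theta^*\|^2\le\frac{2\lambda_nH+16\nu H^2}{\kappa}. \tag{5}$$

*Proof.* Let $\Delta=\widehat\theta-\theta^*$, and take $\theta=\theta^*$ in (2). Use (G1) and $\underline{\mathcal R}(\widehat\theta-c)\ge\underline{\mathcal R}(\Delta)-\mathcal R(\theta^*-c)$ to get
$$\delta\mathcal L(\Delta)+\tfrac{\lambda_n}2\underline{\mathcal R}(\Delta)\le2\lambda_nH.$$
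Both terms on the left are nonnegative. Hence $\delta\mathcal L(\Delta)\le2\lambda_nH$ and $\underline{\mathcal R}(\Delta)\le4H$. Now apply (G2). ∎

### 4.2 Fast rates

In [1], fast rates come from decomposability. Here they come from an approximate projection onto the model. Suppose that $\theta^*$ lies in a set $\Theta$ with the following property.

- **(G3)** $\mathcal R(\theta-\theta')\le\Psi\|\theta-\theta'\|$ for all $\theta,\theta'\in\Theta$, and there is a computable map $\pi:\mathbb R^p\to\Theta$ with $\|\pi(u)-u\|\le(b-1)\operatorname{dist}(u,\Theta)$.

Start from $\theta^0\in\Theta$. Given $\theta^t$, compute $\widehat\theta$ with center $\theta^t$ and set $\theta^{t+1}=\pi(\widehat\theta)$.

**Corollary 3.** *Put $\alpha=b^2\lambda_n\Psi/\kappa$. Assume* (G1)–(G3) *and $128b^2\nu\Psi^2\le\kappa$. Take $\varepsilon=2\alpha\Psi$ and $D\ge\|\theta^0-\theta^*\|+8\alpha$. If (2) holds in every round, then*
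$$\|\theta^t-\theta^*\|\le2^{-t}\|\theta^0-\theta^*\|+8b^2\frac{\lambda_n\Psi}{\kappa}.$$

*Proof.* Let $d_t=\|\theta^t-\theta^*\|$ and $h=d_t+2\alpha$, so that $H\le\Psi h$. We have $d_{t+1}\le b\|\widehat\theta-\theta^*\|$. If $d_t\le D$, then (5) gives
$$d_{t+1}^2\le2\alpha h+h^2/8\le h^2/4+8\alpha^2 .$$
Thus $d_{t+1}\le d_t/2+4\alpha$. The claim, and with it $d_t\le D$, follows by induction. ∎

### 4.3 Linear regression

Let $y=X\theta^*+w$ and $\mathcal L(\theta)=\|y-X\theta\|^2/2n$. The $n$ rows of $X$ are independent, centered, isotropic and $K$-sub-Gaussian, with unknown law. The noise is any vector independent of $X$ with $\|w\|^2\le n\sigma^2$.

**Corollary 4.** *There is a constant $C=C(K)$ such that, for every integer $k\ge1$, with probability at least $1-3e^{-k}$, conditions* (G1) *and* (G2) *hold with*
$$\lambda_n=C\sigma\bar\tau\sqrt{k/n},\qquad\kappa=\tfrac14,\qquad\nu=C\bar\tau^2k/n .$$
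*In particular, under* (G3) *and for $n\gtrsim b^2k\bar\tau^2\Psi^2$, the iterates of Corollary 3 reach error $O\big(b^2\sigma\bar\tau\Psi\sqrt{k/n}\big)$.*

*Proof.* Given $w$, the vector $\nabla\mathcal L(\theta^*)=-X^Tw/n$ is $O(K\sigma/\sqrt n)$-sub-Gaussian. So (4) gives (G1).

Let $S$ be the unit ball of $\underline{\mathcal R}$. Integrating (4) shows that its Gaussian width $\mathbb E\underline{\mathcal R}^*(g)$ is at most $2\bar\tau$. Its radius is therefore at most $3\bar\tau$. The matrix deviation inequality [24] states that, with probability at least $1-2e^{-k}$,
$$\sup_{\Delta\in S}\big|\|X\Delta\|-\sqrt n\|\Delta\|\big|\le C'K^2\big(\operatorname{width}(S)+\sqrt k\operatorname{radius}(S)\big).$$
Hence $\|\Delta\|\le\|X\Delta\|/\sqrt n+5C'K^2\bar\tau\sqrt{k/n}\,\underline{\mathcal R}(\Delta)$ for all $\Delta$. Squaring gives (G2). ∎

In Example 2, let $\Theta$ be the set of tensors of multilinear rank at most $(r,r,r)$. A difference of two such tensors has $2r$ slices of rank at most $2r$ in suitable orthonormal bases, so $\Psi=2r$ is valid. The truncated higher-order SVD gives $b=1+\sqrt3$ [25]. Therefore any polynomial-time $\tau$-certifier, however it works, yields polynomial-time tensor regression from $O(r^2\tau^2\log d)$ samples for all these designs.

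## 5. A Sharp Threshold for Gaussian Noise

When the noise is Gaussian, no factor needs to be lost.

**Theorem 2.** *Suppose that a test accepts $g$ with probability $\alpha$. There is an algorithm that, given $\beta$, $\eta$ and $y=\theta^*+g$ with $\|\theta^*\|\le\beta$, returns $\widehat\theta$ with $\|\widehat\theta\|\le\beta$ such that the test accepts $y-\widehat\theta$ with probability at least $\alpha-\eta$. It uses $\mathrm{poly}(p,\beta,1/\eta)$ operations and calls to the test.*

*If the test is a $\tau$-certifier and $\|\theta^*\|=\beta$, then for $t>0$, with probability at least $\alpha-\eta-e^{-t^2/2}$,*
$$\langle\widehat\theta,\theta^*\rangle\ge\beta^2-\tau\mathcal R(\theta^*)-t\beta\qquad\text{and}\qquad\|\widehat\theta-\theta^*\|^2\le2\tau\mathcal R(\theta^*)+2t\beta. \tag{6}$$

**Remarks.** Let $\mathcal U$ be any spanning set of unit vectors, and let $\mathcal R^*(w)=\sup_{u\in\mathcal U}|\langle u,w\rangle|$. In the spiked model $y=\beta u+g$ with $u\in\mathcal U$, the bound (6) reads
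$$\langle\widehat\theta/\beta,u\rangle\ge1-(\tau+t)/\beta .$$
Suppose that $\tau\to\infty$ and $\alpha\to1$. We obtain nonvanishing correlation when $\beta\ge(1+\epsilon)\tau$, and consistency when $\beta/\tau\to\infty$. So in every such model, hardness of recovery implies hardness of certification.

The constant one cannot be improved. When $\mathcal U$ is the standard basis, $\tau=\sqrt{2\log p}$ is certifiable, and it is classical that recovery is impossible for $\beta\le(1-\epsilon)\tau$.

## 6. Discussion

We have shown that certifying the dual norm of Gaussian noise suffices to obtain the main features of the theory in [1]. These are a convex noise condition, deterministic error bounds, and validity for all sub-Gaussian data.

The results are reductions, and they give no new certifier for a particular norm. We do not claim that every efficient estimator yields a certifier. We have not determined whether the factor $\sqrt{\log p}$ can be removed in polynomial time. It would also be interesting to find an analogue for sparse discrete noise, as in random constraint satisfaction.

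## Appendix A. Steered walks and the proof of Theorem 2

Let $F$ be a randomized function on $\mathbb R^p$ with values in $[-1,1]$, and let $f(z)=\mathbb EF(z)$. Fix integers $m$ and $N$, and put $h_i^2=1-i/m$.

A *steered walk* starts at $Z_0=0$. At step $i=0,\dots,m-1$ it uses fresh Gaussian vectors $g_l$ and fresh calls to $F$ to compute
$$G_i=\frac1{Nh_i}\sum_{l=1}^NF(Z_i+h_ig_l)\,g_l .$$
It then chooses a drift $v_i$ from what it has seen so far, and sets
$$Z_{i+1}=Z_i+v_i/m+\xi_{i+1}/\sqrt m,$$
where $\xi_{i+1}\sim N(0,I_p)$ is independent of the past.

**Lemma 2.** *If $\|v_i\|\le B$ and $\langle G_i,v_i\rangle\ge0$ for all $i$, then*
$$\mathbb Ef(Z_m)\ge\mathbb Ef(g)-\eta,\qquad\text{where }\ \eta=2B\sqrt{p/N}+\frac{B^2(1+\log m)}{2m}.$$

*Proof.* Let $M_i(z)=\mathbb Ef(z+h_ig)$, so that $M_0(0)=\mathbb Ef(g)$ and $M_m=f$. Fix $i<m$. Differentiating the Gaussian density gives $\nabla M_i(z)=h_i^{-1}\mathbb E[f(z+h_ig)g]$. Hence
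$$\mathbb E\|G_i-\nabla M_i(Z_i)\|\le h_i^{-1}\sqrt{p/N}.$$
For unit $u$ we also have $|u^T\nabla^2M_iu|\le h_i^{-2}\,\mathbb E|\langle g,u\rangle^2-1|\le h_i^{-2}$.

Averaging $M_{i+1}(Z_{i+1})$ over $\xi_{i+1}$ gives $M_i(Z_i+v_i/m)$. By Taylor's formula and $\langle G_i,v_i\rangle\ge0$, this is at least
$$M_i(Z_i)-\frac Bm\|G_i-\nabla M_i(Z_i)\|-\frac{B^2}{2m^2h_i^2}.$$
Take expectations and sum, using $\sum_{i<m}h_i^{-1}\le2m$ and $\sum_{i<m}h_i^{-2}\le m(1+\log m)$. ∎

A walk can be *driven by an input* $w$. Draw independent standard Gaussian vectors $\zeta_1,\dots,\zeta_m$ with average $\bar\zeta$, and put
$$w_i=w/m+(\zeta_i-\bar\zeta)/\sqrt m .$$
These increments sum to $w$. If $w\sim N(\theta,I_p)$, they are independent with law $N(\theta/m,I_p/m)$.

*Proof of Theorem 2.* Let $F$ be the acceptance indicator. Split $y$ into increments $y_i$ as above, and set
$$Z_{i+1}=Z_i+y_{i+1}+\beta n_i/m,\qquad n_i=G_i/\|G_i\|,$$
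with the convention $0/0=0$. Return $\widehat\theta=-\frac\beta m\sum_in_i$, so that $Z_m=y-\widehat\theta$.

This is a steered walk with drift $v_i=\theta^*+\beta n_i$. We have $\|v_i\|\le2\beta$ and $\langle G_i,v_i\rangle\ge(\beta-\|\theta^*\|)\|G_i\|\ge0$. So Lemma 2 gives the first claim.

If a certifier accepts $y-\widehat\theta$, then $\langle\theta^*,\theta^*+g-\widehat\theta\rangle\le\tau\mathcal R(\theta^*)$. Moreover $\langle\theta^*,g\rangle\ge-t\beta$ except with probability $e^{-t^2/2}$. Together with $\|\widehat\theta\|\le\beta$, this gives (6). ∎

## Appendix B. Proof of Theorem 1

### B.1 Auxiliary results

**Walks toward a target.** Take one or two functions $F$, and let $E_i$ be the span of their gradient estimates at step $i$. Given a target $r$, let $\rho_i$ be the component of $r$ orthogonal to $E_i$. The *walk toward $r$* with deterministic speeds $b_i$ has drift $v_i=b_i\rho_i/\|\rho_i\|$. Lemma 2 applies to each of the functions, and
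$$\langle v_i,r\rangle=b_i\|\rho_i\|. \tag{7}$$

**Cost.** A family of random elements has *cost at most $I$* if there is one probability measure $Q$ such that each of their laws $P$ satisfies $\int(dP/dQ)^2\,dQ\le e^I$. We call $Q$ a reference measure. Elements may be defined only on an event, in which case $P$ has mass less than one. By the Cauchy–Schwarz inequality,
$$\int\varphi\,dP\le e^{I/2}\Big(\int\varphi^2\,dQ\Big)^{1/2}. \tag{8}$$
We use three rules.

1. *Processing.* Mixing laws from the family, or applying a common Markov kernel, does not increase the cost. This is Jensen's inequality.
2. *Chaining.* Suppose that $Y$ has cost $I$. Suppose that, given the past, $Y'$ has cost $I'$ with a reference measure depending only on $Y$. Then $(Y,Y')$ has cost $I+I'$, because densities multiply.
3. *Selection.* An element that always equals one of $n$ elements of cost $I$ has cost $I+3\log n$. Indeed, its law is at most the sum of their laws. Each of these has a density of squared $L^2$ norm at most $ne^I$ with respect to the average of the reference measures.

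**Lemma 3.** *Fix the functions $F$. As $r$ varies, the transcript of positions and gradient estimates of the walk toward $r$ up to step $l$ has cost at most $\sum_{i<l}b_i^2/m$. The reference measure is the law of the walk with zero drift.*

*Proof.* Given the positions, the gradient estimates have the same law under both walks. So the likelihood ratio is
$$L=\exp\sum_{i<l}\big(\langle v_i,Z_{i+1}-Z_i\rangle-\|v_i\|^2/2m\big).$$
Now $L^2$ is the likelihood ratio for the drifts $2v_i$, which has mean one, multiplied by $\exp(\sum_{i<l}\|v_i\|^2/m)$. ∎

**The norm.** Let $Q_1,\dots,Q_J$ be probability measures on the unit ball, and let $q_j\ge2^{j+1}$ be even integers. Let $Q_0$ be uniform on the standard basis, with $q_0=2$. Define
$$\Phi(x)=\max_{0\le j\le J}\frac1{\sqrt{q_j}}\Big(\int|\langle\omega,x\rangle|^{q_j}\,dQ_j(\omega)\Big)^{1/q_j}. \tag{9}$$
This is a norm, and $\|x\|\le\sqrt{2p}\,\Phi(x)$.

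**Lemma 4.** *If $w$ is $\sigma$-sub-Gaussian and $k\ge1$ is an integer, then $\mathbb P[\Phi(w)>e\sigma\sqrt k]\le e^{-k}$.*

*Proof.* For even $q$ and $\|\omega\|\le1$, integrating the tail gives $\mathbb E|\langle\omega,w\rangle|^q\le2(\sigma\sqrt q)^q$. Take $q=kq_j$. By Jensen's and Markov's inequalities, the $j$th term of (9) exceeds $e\sigma\sqrt k$ with probability at most $2e^{-kq_j}$. These probabilities sum to at most $e^{-k}$. ∎

**Policies.** A *policy* is a randomized map from an input $w$ to a pair $(U,\chi)\in\mathbb R^p\times\{0,1\}$, with $\chi=1$ only if the certifier accepted $w+U$. Its *value* for a target $r$ is $V(r)=\mathbb E[\chi\langle U,r\rangle]$, where the input is $g$.

**Lemma 5.** *Let $\Phi$ be a norm of the form (9). Suppose that for each unit vector $r$ we can run a policy with $\|U\|\le200p$ and*
$$\Phi^*(r)\le C_0\,(1+V(r)). \tag{10}$$
*Then the conclusions of Theorem 1 hold with $\underline{\mathcal R}=\Phi^*/(4C_0\tau)$ and $\bar\tau=4eC_0\tau$. The oracle uses $O(p^2\log(2/\delta))$ runs of the policy.*

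*Proof.* By homogeneity it suffices to treat unit $r$. Let $\mu=\mathbb E[\chi(g+U)]$. Since $\mathbb E[\chi\langle g,r\rangle]\ge-1/2$, we have $\langle\mu,r\rangle\ge V(r)-1/2$. Let $\widehat\mu$ be the average of $O(p^2)$ independent copies of $\chi(g+U)$. By Chebyshev's inequality, $\|\widehat\mu-\mu\|\le1/2$ with probability at least $1/2$.

Set $a=(\widehat\mu+2r)/4\tau$. Each copy is either zero or an accepted vector, so (1) gives $\mathcal R^*(a)\le1$. When $\|\widehat\mu-\mu\|\le1/2$, we have $\|a\|\le100p/\tau$ and
$$\langle a,r\rangle\ge(1+V(r))/4\tau\ge\underline{\mathcal R}(r).$$
In particular $\underline{\mathcal R}\le\mathcal R$. Replace $a$ by zero if it violates the norm bound. Repeat $\lceil\log_2(1/\delta)\rceil$ times and keep the answer with the largest $\langle a,r\rangle$. Finally, $\underline{\mathcal R}^*=4C_0\tau\Phi$, so Lemma 4 gives (4). ∎

### B.2 Proof of part (a)

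Let $J=\lceil\log_2p\rceil$ and $q_j=2^{j+1}$. Let $F$ be the acceptance indicator. Divide the $m$ steps into $J$ equal epochs, and use speed $\sqrt{J2^j}$ in epoch $j$. All speeds are at most $\sqrt{2pJ}$. Choose $m$ and $N$ polynomial in $p$ so that $\eta\le1/10$.

The policy runs the walk toward $r$, driven by its input. It returns $U=\frac1m\sum_iv_i$ and the certifier's answer $\chi$ at $Z_m$. By Lemma 2, $\mathbb E\chi\ge2/5$.

Choose a uniformly random step $i_j$ in each epoch $j$, independently of everything else. By (7),
$$V(r)=J^{-1/2}\,\mathbb E\Big[\chi\sum_{j=1}^J2^{j/2}\|\rho_{i_j}\|\Big]. \tag{11}$$
Let $\omega_1,\dots,\omega_J$ be the Gram–Schmidt orthonormalization of $G_{i_1},\dots,G_{i_J}$, with $\omega_j=0$ in case of linear dependence. Let $Q_j$ be the law of $\omega_j$ under zero drift. It does not depend on $r$. Define $\Phi$ by (9).

By Lemma 3, $\omega_j$ has cost at most $\sum_{l\le j}2^l\le2^{j+1}$, with reference measure $Q_j$. Fix $x$ with $\Phi(x)=1$ and $\langle x,r\rangle=\Phi^*(r)$. By (8) and Markov's inequality,
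$$\mathbb P\big[|\langle\omega_j,x\rangle|>11\sqrt{q_j}\big]\le(e/11)^{2^j}\le4^{-2^j}.$$
These bounds sum to less than $1/15$. So with probability at least $1/3$, we have both $\chi=1$ and $|\langle\omega_j,x\rangle|\le11\sqrt{q_j}$ for all $j$.

Write $r=\sum_j\langle r,\omega_j\rangle\omega_j+r^\perp$. For $j\ge2$, the vector $\omega_j$ is orthogonal to $G_{i_{j-1}}$, so $|\langle r,\omega_j\rangle|\le\|\rho_{i_{j-1}}\|$. Also $|\langle r,\omega_1\rangle|\le1$, $\|r^\perp\|\le\|\rho_{i_J}\|$ and $\|x\|\le2^{(J+1)/2}$. On the event above, therefore,
$$\Phi^*(r)\le22\Big(1+\chi\sum_{j=1}^J2^{j/2}\|\rho_{i_j}\|\Big).$$
Taking expectations and using (11) gives $\Phi^*(r)/3\le22(1+\sqrt J\,V(r))$. Hence (10) holds with $C_0=66\sqrt J$, and Lemma 5 proves part (a). ∎

### B.3 Proof of part (b)

In part (a), the $J$ scales share one unit of time, which costs the factor $\sqrt J$. We now give each scale its own walk, steered against the policy of the previous scale. That policy may depend on $r$ only through an approximation of low cost, so each level begins by searching for one.

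Let $s_j=100^j$, and let $J$ be the least integer with $s_J\ge\sqrt p$. Put $q_j=2s_j^2$. Choose $m$ and $N$ polynomial in $p$ so that $\eta\le s_J^{-3}$ for $B=s_J$.

For each $j\le J$ and each $r$ in the unit ball, we define two objects:

- a policy $\Pi_j(r)$ with $\|U\|\le2s_j$, whose value for $r$ is denoted $V_j(r)$;
- a random approximation $Y_j(r)$ in the unit ball.

At level $0$, take $U=0$, let $\chi$ be the certifier's answer, and take $Y_0(r)=0$.

**The construction at level $j\ge1$.** Write $s=s_j$. For $u$ in the unit ball, a *$(u,r)$-walk* is the walk toward $r$ with constant speed $s$ for the two functions $\chi$ and $\chi\langle U,u\rangle/s$, where $(U,\chi)$ is the output of $\Pi_{j-1}(u)$. These functions do not depend on $r$. For a uniformly random step $i$, we call $E_i$ the *sampled subspace* of the walk.

The search maintains a point $u$, initially $0$, and we write $d=\|r-u\|$. It proceeds in rounds. At the start of each round it records $\epsilon=d$ and goes to step 1.

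1. If $d\le s^{-2}$, stop.
2. Draw $s$ independent copies of $Y_{j-1}(u)$. If one is within $\epsilon/2$ of $r$, make it the new $u$ and start a new round.
3. If $d\le2^{-11}\epsilon$, stop.
4. Run $s$ independent $(u,r)$-walks. If no sampled subspace is within $d/4$ of $r$, stop. Otherwise project $r$ onto one that is. Round the coordinates of the projection, in the Gram–Schmidt basis of the two gradient estimates, toward zero to multiples of $s^{-2}/6$. Make the result the new $u$ and return to step 1.

Let $Y_j(r)$ be the final $u$.

The policy $\Pi_j(r)$ first runs this search, independently of its input $w$. If the search stopped at step 1 or 3, it applies $\Pi_{j-1}(u)$ to $w$. If the search stopped at step 4, it runs a $(u,r)$-walk driven by $w$, with total drift $U'=\frac1m\sum_iv_i$. It then applies $\Pi_{j-1}(u)$ to $w+U'$, obtains $(U,\chi)$, and returns $(U'+U,\chi)$.

The returned vector has norm at most $s+2s_{j-1}\le2s$. By Lemma 2 and induction, given any outcome of the search,
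$$\mathbb E\chi\ge1/2-j\eta\ge2/5. \tag{12}$$

**Running time.** The rounding error in step 4 is at most $s^{-2}/4\le d/4$. So each replacement there at least halves $d$, and a round contains at most $11$ such replacements. The value $\epsilon$ starts at most $1$ and at least halves from round to round. Hence there are at most $2\log_2s+2$ rounds, and at most $12(2\log_2s+2)\le2s$ values of $u$. Throughout, $d\le1$.

Level $j$ therefore makes $p^{O(1)}$ calls to level $j-1$. Since $J=O(\log p)$, the total time is $p^{O(\log p)}$.

**The cost of $Y_j(r)$, as $r$ varies, is at most $12s_j^2$.** We use induction on $j$. The first point of a round is either $0$ or one of at most $2s^2$ draws of $Y_{j-1}$. By rules 1 and 3, its cost is at most $12s_{j-1}^2+3\log(2s^2+1)$.

A replacement in step 4 is determined by one of $s$ walks and one of at most $(12s^2+1)^2$ coordinate pairs. By Lemma 3 and rule 3, its conditional cost is at most $s^2+3\log\big(s(12s^2+1)^2\big)$, with a reference measure depending only on the current $u$.

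Apply rule 2 along a round, and then rule 3 to the at most $2s$ possible positions of the final point. The cost of $Y_j(r)$ is at most
$$12s_{j-1}^2+3\log(2s^2+1)+11\Big[s^2+3\log\big(s(12s^2+1)^2\big)\Big]+3\log(2s).$$
Since $s\ge100$, this is at most $12s^2$.

**The norm.** Given the final $u$, draw a fresh copy $Y'$ of $Y_{j-1}(u)$, and put $\omega=(u-Y')/\|u-Y'\|$. By rule 1, $\omega$ has cost at most $12s^2$. Let $Q_j$ be a reference measure for it on the unit ball, and define $\Phi$ by (9).

**The main inequality.** Let $\Lambda=4\cdot10^5$ and $\gamma_j=1+\sum_{l=1}^j4/s_l\le2$. Fix $x$ with $\Phi(x)\le1$. We claim that for all $j\le J$ and $\|r\|\le1$,
$$\mathbb E\big[\langle x,Y_j(r)\rangle+\Lambda s_j\|r-Y_j(r)\|\big]\le\Lambda\big(50V_j(r)+\gamma_j\big). \tag{13}$$
This is clear for $j=0$. Assume it for $j-1$. Write $u=Y_j(r)$, $d=\|r-u\|$ and $\ell(u)=\mathbb E[\|u-Y'\|\mid u]$.

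*Step 1: bounding $\langle x,u\rangle$.* Put $h=\Lambda s/200=2000s$ and $W=|\langle\omega,x\rangle|$. Then $(W-h)_+\le h(W/h)^{s^2}$. By (8) and (9),
$$\mathbb E(W-h)_+\le h\,e^{6s^2}\big(\sqrt2\,s/h\big)^{s^2}\le h\,3^{-s^2}\le\Lambda/(2s).$$
Since $\|u-Y'\|\le2$, it follows that $\mathbb E\langle x,u-Y'\rangle\le h\,\mathbb E\ell(u)+\Lambda/s$. Add the induction hypothesis for the target $u$, noting that $\Lambda s_{j-1}=2h$. This gives
$$\mathbb E\Big[\langle x,u\rangle+\frac{\Lambda s}{200}\ell(u)\Big]\le\Lambda\Big(50\,\mathbb EV_{j-1}(u)+\gamma_{j-1}+\frac1s\Big). \tag{14}$$

*Step 2: bounding the value.* Let $\mathcal V$ be the conditional value of $\Pi_j(r)$ given the search, so that $\mathbb E\mathcal V=V_j(r)$. For the output $U$ of $\Pi_{j-1}(u)$ we have $|\langle U,r-u\rangle|\le2s_{j-1}d=sd/50$. A walk, if one is run, lowers $\mathbb E[\chi\langle U,u\rangle]$ by at most $s\eta$, by Lemma 2. It also contributes $\chi\langle U',r\rangle\ge0$. So in all cases
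$$\mathcal V\ge V_{j-1}(u)-sd/50-s\eta. \tag{15}$$

Call the search *unlucky* in either of the following cases.

- It stops at step 3, although $Y_{j-1}(u)$ is within $\epsilon/2$ of $r$ with probability more than $1/2$.
- It stops at step 4, although a sampled subspace is within $d/4$ of $r$ with probability more than $1/5$.

Each case requires $s$ independent trials to fail. So the search is unlucky with probability at most $2s(4/5)^s$. We show that otherwise
$$50V_{j-1}(u)+sd\le50\mathcal V+\frac s{200}\ell(u)+\frac2s+50s\eta. \tag{16}$$

- *Stop at step 1.* Here $2sd\le2/s$, so (16) follows from (15).
- *Stop at step 3.* Here $\ell(u)\ge\frac12(\epsilon/2-d)\ge400d$. So $2sd\le s\ell(u)/200$, and (16) again follows from (15).
- *Stop at step 4.* For a uniformly random step $i$, (7) and (12) give
$$\mathbb E[\chi\langle U',r\rangle]=s\,\mathbb E[\chi\|\rho_i\|]\ge s\cdot\frac d4\Big(\frac25-\frac15\Big)=\frac{sd}{20}.$$
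This term was dropped in (15). Restoring it gives $\mathcal V\ge V_{j-1}(u)+sd/50-s\eta$, which implies (16).

For an unlucky search, (15) and $d\le1$ give (16) with an extra $2s$ on the right. For $s\ge100$ we have $2/s+50s\eta+4s^2(4/5)^s\le3/s$. Taking expectations,
$$50\,\mathbb EV_{j-1}(u)+s\,\mathbb Ed\le50V_j(r)+\frac s{200}\mathbb E\ell(u)+\frac3s .$$
Multiplying by $\Lambda$ and adding (14) proves (13).

**Conclusion.** We have $\|x\|\le\sqrt{2p}\le\Lambda s_J$. So at level $J$ the left side of (13) is at least $\langle x,r\rangle$. Taking the supremum over $x$ gives $\Phi^*(r)\le50\Lambda(1+V_J(r))$. Lemma 5 now proves part (b), with $c_0=200e\Lambda$. ∎

## Appendix C. Proof of Proposition 1

Put $M=K^{-2}\sqrt{p/2}$, and suppose that $F_{A_0}<M$ on more than three quarters of the sphere. Let $(u,v)$ be a uniformly random orthonormal pair, and define
$$A_1=\{z\in A_0:|\langle u,z\rangle|\le\tau\},\qquad A_2=A_1\cup\{z\in A_0:|\langle v,z\rangle|>\tau/2\}.$$
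By Markov's inequality, $A_1$ has Gaussian measure at least $1/2$. It is thus a $\tau$-certifier for the norm whose dual is $\max\{|\langle u,\cdot\rangle|,\ \tau\|\cdot\|/(2\sqrt p)\}$. Hence $F_{A_1}\ge|\langle u,\cdot\rangle|$.

Let $x_\pm=\sqrt{p/2}\,(u\pm v)$, and let $\bar x=\sqrt{p/2}\,u$ be their midpoint.

Run the algorithm on $x_\pm$ with oracle $A_0$. Given the input, $(u\mp v)/\sqrt2$ is uniform on the unit sphere orthogonal to it, independently of the queries. A query $z\in A_0\setminus A_2$ must satisfy $|\langle u\mp v,z\rangle|>\tau/2$. By the standard bound on spherical caps, this has probability at most $2e^{-\tau^2/128}$ for each query. So except with probability $0.1$, the run is identical to the run with oracle $A_2$ and the same random choices.

Next run the algorithm on $\bar x$ with oracle $A_1$. Given $u$, the queries are independent of $v$. A query in $A_2\setminus A_1$ must satisfy $|\langle v,z\rangle|>\tau/2$. So this run, too, agrees with the run for $A_2$ except with probability $0.1$.

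Since $2\cdot\frac14+3(0.1)+6(0.01)<1$, there is an outcome in which $F_{A_0}(x_\pm)<M$, the three pairs of runs agree, and all six outputs are correct. In this outcome, $F_{A_2}(x_\pm)\le KF_{A_0}(x_\pm)<KM$. Convexity gives $F_{A_2}(\bar x)<KM$. But then
$$\sqrt{p/2}\le F_{A_1}(\bar x)\le KF_{A_2}(\bar x)<K^2M=\sqrt{p/2},$$
a contradiction. ∎

## References

[1] S. Negahban, P. Ravikumar, M. J. Wainwright and B. Yu. A unified framework for high-dimensional analysis of $M$-estimators with decomposable regularizers. *Statist. Sci.* 27 (2012), 538–557.

[2] M. Talagrand. Regularity of Gaussian processes. *Acta Math.* 159 (1987), 99–149.

[3] A. Banerjee, S. Chen, F. Fazayeli and V. Sivakumar. Estimation with norm regularization. *NeurIPS*, 2014.

[4] G. Lecué and S. Mendelson. Regularization and the small-ball method I: sparse recovery. *Ann. Statist.* 46 (2018).

[5] V. Chandrasekaran and M. I. Jordan. Computational and statistical tradeoffs via convex relaxation. *PNAS* 110 (2013).

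[6] B. Barak and A. Moitra. Noisy tensor completion via the sum-of-squares hierarchy. *COLT*, 2016.

[7] S. Hopkins, J. Shi and D. Steurer. Tensor principal component analysis via sum-of-squares proofs. *COLT*, 2015.

[8] I. Diakonikolas, S. Hopkins, A. Pensia and S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. *STOC*, 2025.

[9] R. van Handel. On the subgaussian comparison theorem. arXiv:2512.18588.

[10] I. Zadik. A Bayesian proof and interpretation of Talagrand's majorizing measure theorem. arXiv:2605.30321.

[11] D. M. Hua, A. Song and S. Tudose. On Talagrand's convexity conjecture. arXiv:2605.10908.

[12] S. Borst, D. Dadush, N. Olver and M. Sinha. Majorizing measures for the optimizer. *ITCS*, 2021.

[13] A. S. Wein. Computational complexity of statistics: new insights from low-degree polynomials. arXiv:2506.10748.

[14] G. Bresler and T. Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. arXiv:2306.17719.

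[15] P. Kothari, S. Vempala, A. Wein and J. Xu. Is planted coloring easier than planted clique? arXiv:2303.00252.

[16] P. Kothari and R. Livni. Agnostic learning by refuting. arXiv:1709.03871.

[17] S. Vadhan. On learning vs. refutation. *COLT*, 2017.

[18] O. Etesami, S. Mahloujifar and M. Mahmoody. Computational concentration of measure: optimal bounds, reductions, and more. arXiv:1907.05401.

[19] S. Beigi, O. Etesami, M. Mahmoody and A. Najafi. New algorithmic directions in optimal transport and applications for product spaces. arXiv:2509.21502.

[20] J. Lehec. Representation formula for the entropy and functional inequalities. *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).

[21] S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. *SIAM J. Comput.* 44 (2015).

[22] Y. Chu and M. Raginsky. Majorizing measures, codes, and information. *ISIT*, 2023.

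[23] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. *ICML*, 2003.

[24] C. Liaw, A. Mehrabian, Y. Plan and R. Vershynin. A simple tool for bounding the deviation of random matrices on geometric sets. In *Geometric Aspects of Functional Analysis*, Springer, 2017.

[25] L. De Lathauwer, B. De Moor and J. Vandewalle. A multilinear singular value decomposition. *SIAM J. Matrix Anal. Appl.* 21 (2000).
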